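\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[H\"older continuity and Harnack's inequality]{H\"older continuity and Harnack's inequality for parabolic double phase and generalized Orlicz equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

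\begin{abstract}
We prove that bounded weak solutions of
\[
\partial_t u-\dv\bigl(|Du|^{p-2}Du+a(x,t)|Du|^{q-2}Du\bigr)=0
\]
are locally H\"older continuous in the whole range $1<p\le q\le p+\kappa$, when $a$ is of class $\mathcal Z^\kappa$ in space and merely measurable in time. For $p>2N/(N+1)$ we also prove an intrinsic Harnack inequality and a weak Harnack inequality. Neither restriction on the exponents can be relaxed. The theorems hold for equations with measurable coefficients and generalized Orlicz growth, and the equation is not required to be either degenerate or singular. They are new even for an Orlicz function that does not depend on $(x,t)$. The proofs compare the solution with a level that decreases in time according to an ordinary differential equation. Along such a level, the size of the positivity set obeys a differential inequality of logistic type.
\end{abstract}

\maketitle
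\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
This paper develops the De Giorgi--Nash--Moser theory for the parabolic double phase equation
\begin{equation}\label{eq:model}
\partial_t u-\dv\bigl(|Du|^{p-2}Du+a(z)|Du|^{q-2}Du\bigr)=0\qquad\text{in }\Omega_T,
\end{equation}
and for the much larger class of equations
\begin{equation}\label{eq:main}
\partial_t u-\dv A(z,u,Du)=0\qquad\text{in }\Omega_T .
\end{equation}
Here $z=(x,t)$, $\Omega_T=\Omega\times(0,T)$, and $\Omega$ is an open subset of $\RR^N$ with $N\ge2$. All that we ask of the Carath\'eodory map $A$ is that
\begin{equation}\label{eq:structure}
A(z,v,\xi)\cdot\xi\ge\nu H(z,|\xi|),\qquad |A(z,v,\xi)|\,|\xi|\le L\,H(z,|\xi|),
\end{equation}
where $0<\nu\le L$ and $H$ is a growth function in the following sense.

\begin{definition}\label{def:H}
Let $1<p\le q<\infty$, $c_H\ge1$ and $\mu\in[0,1]$. A Borel function $H:\Omega_T\times[0,\infty)\to[0,\infty)$ with $H(\cdot,0)=0$ is a \emph{growth function} if
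\begin{enumerate}[(H1)]
\item $s\mapsto H(z,s)/s^p$ is nondecreasing and $s\mapsto H(z,s)/s^q$ is nonincreasing on $(0,\infty)$;
\item $c_H^{-1}\le H(z,1)\le c_H$;
\item $H(x,t,s)\le c_HH(x',t,s)$ whenever $|x-x'|\le1$, $s\ge\mu$ and $s|x-x'|\le1$.
\end{enumerate}
\end{definition}

These are the usual hypotheses of the elliptic theory of bounded solutions \cite{HHL}, imposed on each time slice. No regularity in time is required. There are three basic examples.

\begin{enumerate}[(a)]
\item \emph{Double phase growth.} Let $H(z,s)=s^p+a(z)s^q$, where $a\ge0$ is a bounded Borel function that belongs, uniformly in $t$, to the class $\mathcal Z^\kappa$ of \cite{BCFM}:
\begin{equation}\label{eq:Z}
a(x,t)\le c_a\bigl(a(x',t)+|x-x'|^\kappa\bigr),\qquad \kappa\in(0,\infty).
\end{equation}
This includes coefficients that are $\kappa$-H\"older continuous in $x$. If $q\le p+\kappa$, then $|x-x'|^\kappa s^q\le s^p$ in the range of (H3). Hence $H$ is a growth function with $\mu=0$.
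\item \emph{Orlicz growth.} If $H$ does not depend on $x$, then (H3) holds trivially with $\mu=0$.
\item \emph{Variable exponent growth.} The function $H=s^{p(x,t)}$ is a growth function with $\mu=1$ if the exponent is bounded away from $1$ and $\infty$ and is log-H\"older continuous in $x$, uniformly in $t$.
\end{enumerate}

For elliptic equations, H\"older continuity and Harnack's inequality are known in all these cases \cite{Lieberman,CM,BCM,HHL}. For parabolic equations with $H=s^2$ they are the theorems of Nash \cite{Nash} and Moser \cite{Moser}. For $H=s^p$, H\"older continuity is due to DiBenedetto when $p>2$ and to Chen and DiBenedetto when $p<2$; see \cite{DB}. The intrinsic Harnack inequality with measurable coefficients was proved by DiBenedetto, Gianazza and Vespri, in \cite{DGV08} for $p>2$ and in \cite{DGV10} for $2N/(N+1)<p<2$. Weak Harnack inequalities are in \cite{Kuusi,GLL}. The two regimes are handled by different arguments, and solutions behave differently in them. In the degenerate regime positivity persists but spreads slowly. In the singular regime it spreads at once but may disappear in finite time.

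The known results for nonstandard growth inherit this division. For an Orlicz function $H=H(s)$, Hwang and Lieberman \cite{HL1,HL2} proved H\"older continuity when $p\ge2$ or $q\le2$. For generalized Orlicz growth, Skrypnik and Voitovych \cite{SV} proved continuity at those points $z_0$ where $H(z_0,s)/s^2$ is monotone for large $s$, under a continuity condition in both $x$ and $t$. Variable exponents that are log-H\"older continuous in $(x,t)$ are treated in \cite{AZ}. For \eqref{eq:model} with $p>2N/(N+1)$ and a coefficient that is H\"older continuous in space and time, Buryachenko and Skrypnik \cite{BS} obtained continuity and a Harnack type inequality near a point $z_0$, in a form that depends on the value $a(z_0)$. Further Harnack inequalities are available in the degenerate case \cite{SSY1,SSY2} and in the singular case \cite{Skrypnik}. Kim, Moring and S\"arki\"o \cite{KMS} proved H\"older continuity for $2\le p\le q\le p+\kappa$ and $a\in C^{\kappa,\kappa/2}$. If $A$ is differentiable and elliptic in $\xi$ and regular in $x$, other methods apply: see Antonini \cite{Antonini} for mixed Orlicz growth and Oh \cite{Oh} for $a=a(t)$. They do not reach equations with measurable coefficients.

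Our starting point is the work of Sen and Siltakoski \cite{SS}. They extend the theorem of \cite{KMS} to coefficients that belong to $\mathcal Z^\kappa$ in space and time and are almost monotone along a fixed space-time direction. They note that the corresponding H\"older theory is missing in the singular case, and they raise the question of the optimal time regularity of $a$; see \cite[Remark 1.4 and Section 2.2]{SS}.

We show that H\"older continuity and Harnack's inequality require no regularity in time, and no information on whether the equation is degenerate or singular. The two issues are linked. If $p<2<q$ and $a$ is the indicator function of a Borel set of times, then \eqref{eq:model} may change type within every time interval. The equation then cannot be reduced to one of the two classical regimes by passing to a small cylinder.

\subsection{Main results}
We work with solutions in the natural energy class.

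\begin{definition}[Weak solution]
Let $u\in C((0,T);L^2_{\rm loc}(\Omega))\cap L^1_{\rm loc}(0,T;W^{1,1}_{\rm loc}(\Omega))$ and $H(\cdot,|Du|)\in L^1_{\rm loc}(\Omega_T)$. We call $u$ a \emph{weak supersolution} of \eqref{eq:main} if
\[
\iint_{\Omega_T}\bigl(-u\,\partial_t\varphi+A(z,u,Du)\cdot D\varphi\bigr)\,dz\ge0
\]
for all nonnegative $\varphi\in C_0^\infty(\Omega_T)$, and a \emph{weak solution} if equality holds.
\end{definition}

Throughout the paper \eqref{eq:structure} and (H1)--(H3) are in force, $M\ge1$ is a bound for the solution, and
\[
\data:=(N,p,q,\nu,L,c_H,M).
\]

\begin{theorem}[H\"older continuity]\label{thm:holder}
Let $1<p\le q<\infty$. There is $\gamma=\gamma(\data)\in(0,1)$ such that every weak solution of \eqref{eq:main} with $|u|\le M$ has a continuous representative satisfying
\[
|u(z_1)-u(z_2)|\le c\,|z_1-z_2|^\gamma\qquad\text{for all }z_1,z_2\in\mathcal K,
\]
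for every compact set $\mathcal K\subset\Omega_T$. The constant $c$ depends only on $\data$, $\mathcal K$ and $\Omega_T$.
\end{theorem}

Bounded solutions are from now on identified with this representative. In Harnack's inequality, the waiting time is determined by an ordinary differential equation.

\begin{definition}[Level curve]\label{def:curve}
Given a ball $B_r(x_0)\subset\Omega$, put
\begin{equation}\label{eq:clock}
\Theta(t,k):=\frac{H(x_0,t,k/r)}{k^2},\qquad k>0 .
\end{equation}
For $\Lambda>0$, a \emph{$\Lambda$-curve} for this ball is a positive, locally Lipschitz solution of
\begin{equation}\label{eq:curve}
k'(t)=-\Lambda\,k(t)\,\Theta(t,k(t))\qquad\text{for a.e. }t .
\end{equation}
\end{definition}

For the model equation, \eqref{eq:curve} reads $k'=-\Lambda\bigl(r^{-p}k^{p-1}+a(x_0,t)r^{-q}k^{q-1}\bigr)$. The next theorem says that if a nonnegative solution reaches such a curve at one point of the ball, then it lies above the curve in the whole ball once the curve has dropped by a fixed factor.

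\begin{theorem}[Harnack inequality]\label{thm:harnack}
Let $p>2N/(N+1)$. There is $\Lambda_0=\Lambda_0(\data)$, and for each $\Lambda\ge\Lambda_0$ there is $\eta=\eta(\data,\Lambda)\in(0,1)$, with the following property. Let $u$ be a weak solution of \eqref{eq:main} with $0\le u\le M$. Let $r\le1/5$, $t_0<t_1<t_2$ and $B_{5r}(x_0)\times[t_0,t_2]\Subset\Omega_T$. Let $k$ be a $\Lambda$-curve for $B_r(x_0)$ on $[t_1,t_2]$ such that
\[
\mu r\le k(t_2)\le\eta\,k(t_1)\qquad\text{and}\qquad\int_{t_0}^{t_1}\Theta(t,k(t_1))\,dt\ge1 .
\]
Then
\[
\sup_{B_r(x_0)}u(\cdot,t_1)\ge k(t_1)\qquad\Longrightarrow\qquad\inf_{B_r(x_0)}u(\cdot,t_2)\ge k(t_2).
\]
In particular, if $k(t_2)=\eta k(t_1)$, the forward and backward inequalities hold:
\begin{alignat}{2}
u(x_0,t_1)&\le\eta^{-1}\inf_{B_r(x_0)}u(\cdot,t_2)&\qquad&\text{if }k(t_1)=u(x_0,t_1),\label{eq:forward}\\
\sup_{B_r(x_0)}u(\cdot,t_1)&\le2\eta^{-1}u(x_0,t_2)&&\text{if }k(t_2)=2u(x_0,t_2).\label{eq:backward}
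\end{alignat}
\end{theorem}

\begin{theorem}[Weak Harnack inequality]\label{thm:weak}
Let $p>2N/(N+1)$ and $\alpha\in(0,1]$. There is $\Lambda_0=\Lambda_0(\data,\alpha)$, and for each $\Lambda\ge\Lambda_0$ there is $\eta=\eta(\data,\alpha,\Lambda)\in(0,\alpha)$, with the following property. Let $u$ be a weak supersolution of \eqref{eq:main} with $0\le u\le M$. Let $r\le1/5$ and $B_{5r}(x_0)\times[t_1,t_2]\Subset\Omega_T$. Let $k$ be a $\Lambda$-curve for $B_r(x_0)$ on $[t_1,t_2]$ with $k(t_1)\le M$ and $\mu r\le k(t_2)\le\eta k(t_1)$. Then
\[
\fint_{B_{3r}(x_0)}u(x,t_1)\,dx\ge\alpha\,k(t_1)\qquad\Longrightarrow\qquad u(\cdot,t_2)\ge k(t_2)\quad\text{a.e. in }B_r(x_0).
\]
\end{theorem}

Some comments on the statements and the proofs are in order.

\begin{remark}
(i) By example (a), Theorem \ref{thm:holder} applies to \eqref{eq:model} for all $1<p\le q\le p+\kappa$ under the spatial condition \eqref{eq:Z} alone. So do Theorems \ref{thm:harnack} and \ref{thm:weak}, with $\mu=0$, when $p>2N/(N+1)$. The constants do not depend on the position of the ball relative to the set $\{a=0\}$. As far as we know, the three theorems are new for $p<2<q$ even when $H=H(s)$. They are also new for \eqref{eq:model} with $p\ge2$ when $a$ is only measurable in time. We do not treat systems or unbounded solutions.

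(ii) If $H$ does not depend on $t$, the waiting time in \eqref{eq:forward} is
\[
t_2-t_1=\frac1\Lambda\int_{\eta u(x_0,t_1)}^{u(x_0,t_1)}\frac{s\,ds}{H(x_0,s/r)} .
\]
For $H=s^p$ this is a constant multiple of $u(x_0,t_1)^{2-p}r^p$, as in \cite{Moser,DGV08,DGV10}. The bound $M$ enters $\gamma$, $\Lambda_0$ and $\eta$ only through Lemma \ref{lem:freeze}. If $H$ does not depend on $x$, these constants do not depend on $M$.

(iii) Both restrictions on the exponents are optimal. By \cite{FMM}, there are exponents with $q-p$ larger than, but arbitrarily close to, $\kappa$, and coefficients $a\in C^{0,\kappa}$, for which \eqref{eq:model} has a bounded discontinuous stationary solution. Next let $p=2N/(N+1)$. The $p$-Laplace equation then has the explicit solution
\[
U(x,t)=\bigl(|x|^{\frac{2N}{N-1}}+e^{bt}\bigr)^{-\frac{N-1}2},\qquad b=\frac{2N^p}{N-1};
\]
see \cite{DGV12}. Hence $u(x,t)=\eps U(Rx,\eps^{p-2}R^pt)$ is a solution as well, and $u\le1$ for $t\ge-2\eps^{2-p}r^p$ if $\eps$ is small in terms of $Rr$. For each fixed $c>0$, the ratio $u(0,c\eps^{2-p}r^p)/u(0,0)=\exp(-c(NRr)^p)$ tends to $0$ as $R\to\infty$. After a translation in time, this shows that \eqref{eq:forward} fails.

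(iv) For $H=s^p$, dividing $u$ by a $\Lambda$-curve amounts to the exponential change of variables of DiBenedetto, Gianazza and Vespri \cite{DGV08,DGV12}. It produces a term of order zero with a favourable sign, which is discarded there. We keep this term and take $\Lambda$ so large that it absorbs the error caused by the cut-off function. The weighted mean $F(t)$ of a concave truncation of $u/k$ then increases at a definite rate whenever $F(1-F)$ is not small. At each instant only one level is involved, and all terms carry the same factor $\Theta(t,k(t))$. This is why neither the monotonicity of $\Theta$ in $k$ nor its regularity in $t$ matters. For the Harnack inequalities we use a second moving level, which descends from $M$, together with an expanding cut-off function.

Several other ingredients are classical. Differential inequalities for concave functions of $u$, combined with a weighted Poincar\'e inequality, go back to \cite{Nash,Moser}. For the passage from expansion of positivity to H\"older continuity, see \cite{Liao}. The point selection in Lemma \ref{lem:point} follows an idea of Krylov and Safonov \cite{KS}, which is also used in \cite{DGV08}. Mollification in space alone was used in \cite{BGS} to treat growth functions that are discontinuous in time.
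\end{remark}

\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:notation}
\begin{enumerate}[(i)]
\item The letter $c$ denotes a constant $\ge1$ that may change from line to line. It depends only on $\data$ unless we say otherwise. Suprema, infima and oscillations are essential ones.
\item For $s\ge0$ we write $\bar s:=\min\{s,1\}$ and $\Gamma(s):=\min\{s^p,s^q\}$.
\item Let $G$ be continuous and $g$ integrable on an interval. We write $G'\ge g$ if $G(t)-G(s)\ge\int_s^tg$ for all $s<t$. In that case $G$ has bounded variation, and $(KG)'\ge Kg+K'G$ for every positive Lipschitz function $K$.
\item If $u$ is a weak solution and $l\in\RR$, then $l\pm u$ is a weak solution of an equation that satisfies \eqref{eq:structure} with the same $\nu$, $L$ and $H$. By continuity in $\xi$, we have $A(z,v,0)=0$.
\item Most statements refer to the following \emph{local setting}: $r\le1/5$, $I=[t_1,t_2]$, $B_{5r}(x_0)\times I\Subset\Omega_T$, and $u$ is a bounded weak supersolution in $\Omega_T$ with
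\[
0\le u\le M\qquad\text{in }B_{5r}(x_0)\times I .
\]
The function $\Theta$ is given by \eqref{eq:clock}. A \emph{level} is a positive Lipschitz function $k$ on $I$, possibly constant, with $\mu r\le k\le M$.
\item In the local setting we use the variable $y=(x-x_0)/r$. Balls $B_R$ written without a centre lie in the $y$-space and are centred at the origin. For functions of $y$, the symbol $D$ denotes the gradient in $y$.
\end{enumerate}

\subsection{Level curves}
By (H1),
\begin{equation}\label{eq:Theta}
\lambda^{p-2}\Theta(t,k)\le\Theta(t,\lambda k)\le\lambda^{q-2}\Theta(t,k)\qquad\text{for }\lambda\ge1 .
\end{equation}
Together with (H2), this shows that $\Theta(t,\cdot)$ is Lipschitz and lies between two positive constants on each compact subset of $(0,\infty)$, uniformly in $t$. By Carath\'eodory's theorem, exactly one $\Lambda$-curve passes through each point of $(0,T)\times(0,\infty)$. It is strictly decreasing, and it can be continued in both directions as long as its graph stays in a compact subset of $(0,T)\times(0,\infty)$. Along it,
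\begin{equation}\label{eq:identities}
\int_s^t\Theta(t',k(t'))\,dt'=\frac1\Lambda\log\frac{k(s)}{k(t)},\qquad (k^2)'=-2\Lambda H(x_0,t,k/r).
\end{equation}
If $\tilde k$ is a $\tilde\Lambda$-curve for the same ball with $\tilde\Lambda\ge\Lambda$, then
\begin{equation}\label{eq:comparison}
\tilde k(t')=k(t')\qquad\Longrightarrow\qquad\tilde k(t)\ge k(t)\quad\text{for }t\le t'.
\end{equation}
Indeed, where $k>\tilde k$ we have $(k-\tilde k)'\ge-C(k-\tilde k)$ with a local Lipschitz constant $C$. A positive difference therefore cannot vanish at a later time.

The next lemma is the only quantitative use of (H3).

\begin{lemma}\label{lem:freeze}
Let $r\le1/5$, $B_{5r}(x_0)\subset\Omega$, $k>0$ and $\mu r\le k\le M$. Then, for $x\in B_{5r}(x_0)$, $t\in(0,T)$ and $s\ge0$,
\[
c^{-1}\Gamma(s)\,\Theta(t,k)\le\frac{H(x,t,sk/r)}{k^2}\le c\max\{s^p,s^q\}\,\Theta(t,k).
\]
\end{lemma}

\begin{proof}
The number $s_0=\min\{k/r,1/(5r)\}$ satisfies $s_0\ge\mu$, $s_0|x-x_0|\le1$ and $s_0\le k/r\le5Ms_0$. By (H3) at $s_0$ and by (H1), the values $H(x,t,k/r)$ and $H(x_0,t,k/r)$ are comparable. This is the claim for $s=1$. The general case follows from (H1).
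\end{proof}

\subsection{Approximation lemmas and energy estimate}
Let $f_\delta$ denote the convolution of $f$, in the variable $x$ only, with a standard even mollifier of radius $\delta\le1$.

\begin{lemma}[Space approximation]\label{lem:mollify}
Let $f$ be bounded, let $f(\cdot,t)\in W^{1,1}_{\rm loc}(\Omega)$, and let $B_\delta(x)\Subset\Omega$. Then, at $z=(x,t)$,
\[
H(z,|Df_\delta(z)|)\le c\bigl(1+[H(\cdot,|Df|)]_\delta(z)\bigr),
\]
where $c$ depends on $\data$ and $\|f\|_\infty$.
\end{lemma}

\begin{proof}
Put $s=|Df_\delta(z)|$, so that $s\le c/\delta$. If $s\le1$, the claim follows from (H2). Let $s>1$. By (H3) at $\min\{s,1/\delta\}$ and by (H1), we have $H(x,t,s)\le cH(x',t,s/2)$ for $x'\in B_\delta(x)$. Since $H(x',t,\sigma)/\sigma$ is nondecreasing in $\sigma$,
\[
|Df(x',t)|\le\frac s2+\frac s2\,\frac{H(x',t,|Df(x',t)|)}{H(x',t,s/2)}\le\frac s2+cs\,\frac{H(x',t,|Df(x',t)|)}{H(z,s)} .
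\]
Integrating against the mollifier gives $s\le s/2+cs\,[H(\cdot,|Df|)]_\delta(z)/H(z,s)$, and the claim follows.
\end{proof}

\begin{lemma}[Chain rule]\label{lem:chain}
Let $u$ be a bounded weak supersolution and put $\mathbf A=A(z,u,Du)$. Let $B$ be a ball with $Q=B\times[s_1,s_2]\Subset\Omega_T$. Let $k=k(t)>0$ and $w=w(x,t)\ge0$ be Lipschitz for $t\in[s_1,s_2]$, with $w=0$ for $x\notin B$. If $\Psi\in C^2(\RR)$ is nondecreasing and $v=u/k$, then
\begin{equation}\label{eq:chain}
\int\Psi(v)w\,dx\,\Big|_{s_1}^{s_2}\ge\iint_Q\Bigl(-\frac1k\mathbf A\cdot D\bigl(\Psi'(v)w\bigr)-\frac{k'}k\,v\Psi'(v)w+\Psi(v)\partial_tw\Bigr)dz .
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $u$, $k$, $w$ and $\Psi$, but not on $\delta$. Since $H(z,s)/s$ is nondecreasing in $s$, \eqref{eq:structure} gives
\begin{equation}\label{eq:young}
|\mathbf A|\,s\le L\bigl(H(z,|Du|)+H(z,s)\bigr)\qquad\text{for all }s\ge0 .
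\end{equation}
In particular $\mathbf A\in L^1_{\rm loc}(\Omega_T)$. For small $\delta$ we have $\partial_tu_\delta\ge\dv\mathbf A_\delta$ in the sense of distributions near $\overline Q$, and $u_\delta$ and $Du_\delta$ are continuous there. Mollify this inequality in time with a parameter $h$, multiply by $\Psi'(u_{\delta,h}/k)w/k\ge0$, and integrate over $Q$. As $h\to0$, the functions $u_{\delta,h}$ and $Du_{\delta,h}$ converge uniformly and $\mathbf A_{\delta,h}$ converges in $L^1$. We obtain \eqref{eq:chain} with $u_\delta$ and $\mathbf A_\delta$ in place of $u$ and $\mathbf A$.

Now let $\delta\to0$. The terms without $\mathbf A$ converge because $u$ is bounded. Put $\phi^\delta=\Psi'(u_\delta/k)w/k$ and $\phi=\Psi'(v)w/k$. It remains to prove that
\begin{equation}\label{eq:limit}
\iint\mathbf A_\delta\cdot D\phi^\delta\,dz=\iint\mathbf A\cdot D(\phi^\delta)_\delta\,dz\longrightarrow\iint\mathbf A\cdot D\phi\,dz .
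\end{equation}
We have $D\phi^\delta\to D\phi$ in $L^1$, and therefore $D(\phi^\delta)_\delta\to D\phi$ in $L^1$. The functions $\phi^\delta$ are uniformly bounded, vanish for $x\notin B$, and satisfy $|D\phi^\delta|\le c(1+|Du_\delta|)$. Applying Lemma \ref{lem:mollify} first to $\phi^\delta$ and then to $u$, we find
\[
H\bigl(z,|D(\phi^\delta)_\delta|\bigr)\le c\Bigl(1+\bigl[[H(\cdot,|Du|)]_\delta\bigr]_\delta\Bigr).
\]
The right-hand side converges in $L^1_{\rm loc}(\Omega_T)$. By \eqref{eq:young}, the functions $\mathbf A\cdot D(\phi^\delta)_\delta$ are uniformly integrable, and Vitali's theorem gives \eqref{eq:limit}.
\end{proof}

We use the chain rule with the following concave truncations. For $\beta\in(0,1]$ and $s\ge0$, let
\[
\Psi_\beta(s):=\frac{(1+\beta)\bar s-\bar s^{\,1+\beta}}\beta .
\]
Then $\Psi_\beta$ is concave and of class $C^1$, it equals $1$ on $[1,\infty)$, and
\begin{equation}\label{eq:Psi}
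\Psi_\beta'(s)=\frac{1+\beta}\beta(1-\bar s^{\,\beta}),\qquad
\bar s\le\Psi_\beta(s)\le\frac{1+\beta}\beta\,\bar s,\qquad
\Psi_\beta(s)-s\Psi_\beta'(s)=\bar s^{\,1+\beta}.
\end{equation}
From now on the equation is used only through the following estimate.

\begin{lemma}[Energy estimate with a moving level]\label{lem:energy}
In the local setting, let $k$ be a level, let $\lambda\in[1,4]$, and put
\[
v(y,t)=\frac{u(x_0+ry,t)}{\lambda k(t)} .
\]
Let $\zeta:\RR^N\times I\to[0,1]$ be Lipschitz, with $\zeta=0$ for $|y|\ge5$ and $|D\zeta|\le b$, where $b\ge1$. Let $m\ge q+1$ and $\beta\in(0,1]$, and write $w=\zeta^m$, $\Psi=\Psi_\beta$ and $\theta=(1-\beta)(p-1)$. Then
\begin{equation}\label{eq:energy}
\begin{split}
\Bigl(\int\Psi(v)w\,dy\Bigr)'\ge{}&\Theta(t,k)\Bigl(\frac1c\int\Gamma(|D\bar v|)w\,dy-cb^q\int\Psi'(v)v^\theta\zeta^{m-q}\,dy\Bigr)\\
&-\frac{k'}k\int v\Psi'(v)w\,dy+\int\Psi(v)\partial_tw\,dy
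\end{split}
\end{equation}
on $I$, where $c=c(\data,\beta,m)$ and $v^0:=1$.
\end{lemma}

\begin{proof}
Put $\mathbf a=\mathbf A/(\lambda kr)$ and $\cH(s)=H(x,t,s\lambda k/r)/(\lambda k)^2$, where $x=x_0+ry$. By \eqref{eq:structure} and Lemma \ref{lem:freeze}, with $\Theta=\Theta(t,k(t))$,
\begin{equation}\label{eq:scaled}
\begin{gathered}
\mathbf a\cdot Dv\ge\nu\cH(|Dv|),\qquad|\mathbf a|\,|Dv|\le L\cH(|Dv|),\\
c^{-1}\Theta\,\Gamma(s)\le\cH(s)\le c\,\Theta\max\{s^p,s^q\}.
\end{gathered}
\end{equation}
Let $\psi(s)=-\Psi''(s)=(1+\beta)s^{\beta-1}$ for $0<s<1$, and let $\psi=0$ elsewhere. Choose $\psi_j\in C_0^\infty((0,1))$ with $0\le\psi_j\uparrow\psi$, and define $\Psi_j$ by $\Psi_j(0)=0$ and $\Psi_j'(s)=\int_s^\infty\psi_j$. Apply Lemma \ref{lem:chain} with $\Psi_j$ and $\lambda k$, and let $j\to\infty$. The term containing $\psi_j$ converges by monotone convergence, and the others by dominated convergence. This yields \eqref{eq:energy} with its first line on the right replaced by
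\begin{equation}\label{eq:diffusion}
\int\bigl(\psi(v)\,\mathbf a\cdot Dv\;w-\Psi'(v)\,\mathbf a\cdot Dw\bigr)\,dy .
\end{equation}

Since $Dv=0$, and hence $\mathbf a=0$, almost everywhere on $\{v=0\}$, the integrand vanishes almost everywhere outside the set $\{0<v<1,\ \zeta>0\}$. On this set we have $\Psi'(v)\le\psi(v)v^{1-\beta}/\beta$ and $|Dw|\le mb\zeta^{m-1}$. Put
\[
s_*=\frac{2Lmb}{\nu\beta}\,\frac{v^{1-\beta}}\zeta .
\]
Where $|Dv|\ge s_*$, we have $|\mathbf a|\le L\cH(|Dv|)/s_*$, and so $\Psi'(v)|\mathbf a||Dw|\le\frac\nu2\psi(v)\cH(|Dv|)w$. Where $|Dv|<s_*$, we have
\[
|\mathbf a|\le L\frac{\cH(s_*)}{s_*}\le c\,\Theta\max\{s_*^{p-1},s_*^{q-1}\}\le c\,\Theta\,b^{q-1}\zeta^{1-q}v^\theta .
\]
The integrand in \eqref{eq:diffusion} is therefore at least
\[
\frac\nu2\psi(v)\cH(|Dv|)w-c\,\Theta\,b^q\,\Psi'(v)v^\theta\zeta^{m-q}.
\]
Since $\psi\ge1$ on $(0,1)$, the claim follows from \eqref{eq:scaled}.
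\end{proof}

\subsection{Further auxiliary lemmas}
We need a weighted Poincar\'e inequality and an inequality of Nash type.

\begin{lemma}\label{lem:poincare}
Let $w(y)=(1-|y|/5)_+^{q+1}$, and let $\pi$ be the probability measure proportional to $w\,dy$. If $f\in W^{1,1}(B_5)$, $0\le f\le1$ and $F=\int f\,d\pi$, then
\[
F(1-F)\le\int f(1-f)\,d\pi+c(N,q)\int|Df|\,d\pi .
\]
\end{lemma}

\begin{proof}
The difference $F(1-F)-\int f(1-f)\,d\pi$ equals $\frac12\iint(f(y)-f(y'))^2\,d\pi(y)\,d\pi(y')$. We have $w(y)w(y')\le\min\{w(y),w(y')\}$, and the sets $B^s=\{w>s\}$ are balls contained in $B_5$. By the Poincar\'e inequality on balls, the difference is at most
\[
c\int_0^1\int_{B^s}\int_{B^s}|f(y)-f(y')|\,dy\,dy'\,ds\le c\int_0^1\int_{B^s}|Df|\,dy\,ds=c\int|Df|\,w\,dy .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nash}
Let $p\le2$, $\beta\in(0,1]$ and $0<\vartheta\le1/(4N)$. There are $Y_0=Y_0(N)\in(0,1)$ and $c=c(N)$ with the following property. If $B$ is a ball of radius at least $1$, $f\in W^{1,1}(B)$, $0\le f\le1$ and $\int_Bf\,dy\le Y$ with $0<Y\le Y_0$, then
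\[
\int_Bf^{1+\beta}\,dy\le c\,Y^{1+\vartheta\beta}+c\,Y^{\frac pN-6\vartheta}\int_B\Gamma(|Df|)\,dy .
\]
\end{lemma}

\begin{proof}
Let $\delta=Y^\vartheta$ and $S=\{f>\delta\}$. If $Y_0$ is small, then $|S|\le Y^{1-\vartheta}\le|B|/2$. The function $g=(f-\delta)_+$ vanishes on at least half of $B$. H\"older's inequality and the Sobolev--Poincar\'e inequality therefore give
\[
|\{f>2\delta\}|\le\frac1\delta\int_Bg\,dy\le\frac c\delta|S|^{\frac1N}\int_S|Df|\,dy\le c\,Y^{\frac1N-2\vartheta}\int_S|Df|\,dy .
\]
With $l=Y^{4\vartheta-1/N}\ge1$ we have $|Df|\le l+l^{1-p}\Gamma(|Df|)$. Hence
\[
|\{f>2\delta\}|\le c\,Y^{1+\vartheta}+c\,Y^{\frac pN-2\vartheta-4\vartheta(p-1)}\int_B\Gamma(|Df|)\,dy .
\]
Since $p-1\le1$ and $\int_Bf^{1+\beta}\,dy\le(2\delta)^\beta Y+|\{f>2\delta\}|$, the claim follows.
\end{proof}

\section{Expansion of positivity}\label{sec:expansion}

In this section $1<p\le q<\infty$ are arbitrary, and we work in the local setting of Section \ref{sec:notation}. For a level $k$ we define the intrinsic time
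\[
\tau(t):=\int_{t_1}^t\Theta(s,k(s))\,ds .
\]
It is a strictly increasing Lipschitz function on $I$.

\subsection{A De Giorgi lemma for decreasing levels}
It is important that the constant in the next lemma does not depend on how fast the level decreases.

\begin{lemma}\label{lem:degiorgi}
There is $\eps_0=\eps_0(\data)\in(0,1)$ with the following property. If $k$ is a nonincreasing level with $\tau(t_2)=1$ and
\[
\bigl|\{x\in B_{2r}(x_0):u(x,t)<2k(t)\}\bigr|\le\eps_0|B_{2r}(x_0)|\qquad\text{for all }t\in I,
\]
then $u(\cdot,t_2)\ge k(t_2)$ almost everywhere in $B_r(x_0)$.
\end{lemma}

\begin{proof}
For $j\ge0$, put
\[
\lambda_j=1+2^{-j},\qquad v_j=\frac{u(x_0+ry,t)}{\lambda_jk(t)},\qquad Q_j=B_{\lambda_j}\times\bigl\{t\in I:\tau(t)>\tfrac12-2^{-j-1}\bigr\}.
\]
Let $Z_j$ be the measure of $S_j=Q_j\cap\{v_j<1\}$ with respect to $dy\,d\tau$. Then $Z_0\le\eps_0|B_2|$. Choose a cut-off function $\zeta_j$ that equals $1$ on $Q_{j+1}$, vanishes outside $Q_j$, and satisfies $|D\zeta_j|\le2^{j+1}$ and $|\partial_t\zeta_j|\le2^{j+2}\Theta(t,k(t))$. Put $w_j=\zeta_j^{q+1}$ and $f_j=(1-v_j)_+^2w_j$.

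We apply Lemma \ref{lem:energy} with $\beta=1$, for which $\Psi_1(s)=1-(1-s)_+^2$. The term containing $k'$ is nonnegative and can be dropped. Since $f_j(\cdot,t_1)=0$, we obtain
\[
\sup_{t\in I}\int f_j\,dy+\iint\Gamma(|D\bar v_j|)w_j\,dy\,d\tau\le c\,2^{jq}Z_j .
\]
As $s\le1+\Gamma(s)$, we also have $|Df_j|\le2\Gamma(|D\bar v_j|)w_j+c\,2^j\mathbf 1_{S_j}$. By H\"older's inequality and the Sobolev inequality in $W^{1,1}(\RR^N)$,
\[
\iint f_j^{1+\frac1N}\,dy\,d\tau\le c\Bigl(\sup_{t\in I}\int f_j\,dy\Bigr)^{\frac1N}\iint|Df_j|\,dy\,d\tau\le c\,(2^{jq}Z_j)^{1+\frac1N}.
\]
On $S_{j+1}$ we have $f_j\ge(1-\lambda_{j+1}/\lambda_j)^2\ge4^{-j-2}$. Thus $Z_{j+1}\le c\,4^{(q+2)j}Z_j^{1+1/N}$. If $\eps_0$ is small, then $Z_j\to0$ by the lemma on fast geometric convergence \cite[Chapter I, Lemma 4.1]{DB}. Hence $u\ge k$ almost everywhere in $B_r(x_0)\times\{\tau>1/2\}$. The claim follows because $u$ is continuous in time with values in $L^2_{\rm loc}$.
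\end{proof}

\subsection{The logistic inequality}
The following lemma is the key step. It replaces both the propagation of measure in time and the shrinking lemma of the usual approach.

\begin{lemma}\label{lem:logistic}
For every $\sigma\in(0,1/2)$ there are $\Lambda_\sigma\ge1$ and $g_\sigma>0$, depending only on $\data$ and $\sigma$, with the following property. Let the level $k$ be a $\Lambda$-curve with $\Lambda\ge\Lambda_\sigma$. With $\pi$ as in Lemma \ref{lem:poincare}, put
\[
v=\frac{u(x_0+ry,t)}{4k(t)},\qquad F(t)=\int\Psi_{1/2}(v(\cdot,t))\,d\pi .
\]
If $F(t_1)>\sigma$, then $F(t)\ge1-\sigma$ for every $t\in I$ with $\tau(t)\ge1/g_\sigma$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_{1/2}$, $\theta=(p-1)/2$, $\zeta=(1-|y|/5)_+$ and
\[
E(t)=\int\Gamma(|D\bar v|)\,d\pi,\qquad P(t)=\int v\Psi'(v)\,d\pi .
\]

\textbf{Step 1: The differential inequality.} Recall that $0\le\Psi'\le3$ and that $\Psi'(v)=0$ for $v\ge1$. Let $\delta\in(0,1)$. Distinguishing the cases $v\le\delta$, $\zeta\le\delta$ and $\min\{v,\zeta\}>\delta$, we see that
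\[
\Psi'(v)v^\theta\zeta\le3(\delta^\theta+\delta)+\delta^{-q-1}v\Psi'(v)\zeta^{q+1}.
\]
We apply Lemma \ref{lem:energy} with $m=q+1$ and use that $-k'/k=\Lambda\Theta(t,k)$. This gives a constant $c_1=c_1(\data)$ such that
\begin{equation}\label{eq:F}
F'\ge\Theta(t,k)\Bigl(c_1^{-1}E+(\Lambda-c_1\delta^{-q-1})P-c_1(\delta^\theta+\delta)\Bigr).
\end{equation}

\textbf{Step 2: A lower bound for $E$ and $P$.} Let $f=\Psi(v)$. We have $f\le3v$ and $|Df|\le3|D\bar v|$, and concavity gives $1-f\le\Psi'(v)$. Moreover $s\le\eps+\eps^{1-q}\Gamma(s)$ for $s\ge0$ and $\eps\in(0,1]$. Lemma \ref{lem:poincare} therefore yields
\[
F(1-F)\le3P+c\,\eps+c\,\eps^{1-q}E\qquad\text{for a.e. }t\in I .
\]
If $\sigma\le F\le1-\sigma$, the left-hand side is at least $\sigma/2$. Choosing $\eps=\sigma/(4c)$, we find $g_\sigma>0$ such that $c_1^{-1}E+P\ge2g_\sigma$ at almost all such times. Now fix $\delta$ with $c_1(\delta^\theta+\delta)\le g_\sigma$, and put $\Lambda_\sigma=1+c_1\delta^{-q-1}$. By \eqref{eq:F},
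\begin{equation}\label{eq:growth}
F(t)-F(s)\ge g_\sigma\bigl(\tau(t)-\tau(s)\bigr)>0\qquad\text{if $s<t$ and $\sigma\le F\le1-\sigma$ on }[s,t].
\end{equation}

\textbf{Step 3: Conclusion.} The function $F$ is continuous. By \eqref{eq:growth} it cannot reach $\sigma$ from above, so $F>\sigma$ on $I$. Suppose that $F(t)<1-\sigma$. Then $F<1-\sigma$ on all of $[t_1,t]$, since otherwise \eqref{eq:growth} would fail with $s$ equal to the last time before $t$ at which $F=1-\sigma$. Hence \eqref{eq:growth} applies on $[t_1,t]$ and gives $g_\sigma\tau(t)<1$.
\end{proof}

\begin{proposition}[Expansion of positivity]\label{prop:expansion}
For every $\alpha\in(0,1]$ there are $\Lambda_*(\alpha)\ge1$ and $\tau_*(\alpha)\ge1$, depending only on $\data$ and $\alpha$, with the following property. Let the level $k$ be a $\Lambda$-curve with $\Lambda\ge\Lambda_*(\alpha)$. If
\[
\fint_{B_{4r}(x_0)}\min\Bigl\{\frac{u(x,t_1)}{k(t_1)},1\Bigr\}\,dx\ge\alpha\qquad\text{and}\qquad k(t_2)\le e^{-\Lambda\tau_*(\alpha)}k(t_1),
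\]
then $u(\cdot,t_2)\ge k(t_2)$ almost everywhere in $B_r(x_0)$.
\end{proposition}

\begin{proof}
Let $F$ be as in Lemma \ref{lem:logistic}. The density of $\pi$ is bounded below on $B_4$, and we have $\Psi_{1/2}(v)\ge\bar v$ and $\Psi_{1/2}(1/2)<1$. Hence there is $c_2=c_2(N,q)\ge1$ such that $F(t_1)\ge\alpha/c_2$ and
\[
\bigl|\{x\in B_{2r}(x_0):u(x,t)<2k(t)\}\bigr|\le c_2\bigl(1-F(t)\bigr)|B_{2r}(x_0)|\qquad\text{for }t\in I .
\]
Put $\sigma=\min\{\alpha,\eps_0\}/(4c_2)$, $\Lambda_*=\Lambda_\sigma$ and $\tau_*=1+1/g_\sigma$. By \eqref{eq:identities}, $\tau(t_2)\ge\tau_*$. Lemma \ref{lem:logistic} shows that $F\ge1-\sigma$ on the interval where $\tau(t_2)-1\le\tau\le\tau(t_2)$. Lemma \ref{lem:degiorgi} applies on this interval and gives the claim.
\end{proof}

\section{Mass estimates in the supercritical range}\label{sec:mass}

In this section $p>2N/(N+1)$. Condition (H1) remains true if $p$ is decreased. Replacing $p$ by $\min\{p,(2N+1)/(N+1)\}$, we may therefore assume that
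\[
\frac{2N}{N+1}<p<2,\qquad\text{so that}\qquad\chi:=p-2+\frac pN\in\Bigl(0,\frac2N\Bigr).
\]

\subsection{Spreading of mass}
The mass of a supersolution may initially be concentrated on an arbitrarily small set. We show that, for a short time, a fixed part of it survives and descends to a controlled height.

\begin{lemma}\label{lem:spreading}
There are $\ell_0\in(0,1)$, $c_0\in(0,2^{-N})$ and a nonincreasing function $K_*:(0,\ell_0]\to[1,\infty)$, all depending only on $\data$, with the following property. In the local setting, let $h$ be a constant level, let $n\in\{2,3\}$, and suppose that
\[
\fint_{B_{nr}(x_0)}u(x,t_1)\,dx\ge h\qquad\text{and}\qquad\ell:=\int_{t_1}^{t_2}\Theta(t,h)\,dt\in(0,\ell_0].
\]
Then
\[
\fint_{B_{(n+1)r}(x_0)}\min\{u(x,t_2),K_*(\ell)h\}\,dx\ge c_0h .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Parameters.} Put
\[
\beta=\frac\chi4,\qquad\theta=(1-\beta)(p-1),\qquad\sigma=\frac pN-\frac\chi4,\qquad\vartheta=\frac\chi{48},\qquad m=\frac{q+1}{2-p}.
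\]
Then $0<\theta<1$, $\vartheta\le1/(4N)$, $m\ge q+1$, $m-q\ge\theta m$, and
\begin{equation}\label{eq:exponents}
\sigma+p-2=\frac{3\chi}4,\qquad\sigma+\theta\ge1+\frac\chi2,\qquad\frac pN-6\vartheta=\sigma+\frac\chi8 .
\end{equation}
Fix $\eps\in(0,\chi/2]$, depending only on $N,p,q$, so small that
\begin{equation}\label{eq:eps}
(1-m\eps)(1+\vartheta\beta)\ge1+\eps,\qquad(1-m\eps)\Bigl(\sigma+\frac\chi8\Bigr)-m\eps\ge\sigma+\eps .
\end{equation}
A large number $K_0=K_0(\data)\ge1$ will be chosen below. The constants $c$ do not depend on it.

\textbf{Step 2: The level and the cut-off function.} Define $K:I\to[1,\infty)$ by $K(t_1)=M/h$ and
\[
K'=-K^{1+\sigma}\Theta(t,Kh)\quad\text{as long as }K>K_0,\qquad K'=0\quad\text{once }K\le K_0 .
\]
Then $h\le Kh\le M$, so $k=Kh$ is a level. While $K>K_0$, \eqref{eq:Theta} and \eqref{eq:exponents} give $(K^{-3\chi/4})'\ge\frac{3\chi}4\Theta(t,h)$. Therefore
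\begin{equation}\label{eq:Kstar}
K(t_2)\le K_*(\ell):=\max\bigl\{K_0,(3\chi\ell/4)^{-4/(3\chi)}\bigr\}.
\end{equation}
Let
\[
\zeta(y,t)=\frac14\Bigl(n+\frac12+\frac12K(t)^{-\eps}-|y|\Bigr)_+,\qquad w=\zeta^m .
\]
Then $0\le\zeta\le1$, $\zeta\ge1/8$ on $B_n$, $\zeta=0$ outside $B_{n+1}$, and
\begin{equation}\label{eq:wt}
K\,\partial_tw=\frac{m\eps}8K^{-\eps}|K'|\,\zeta^{m-1}\ge0 .
\end{equation}
With $v=u(x_0+ry,t)/(K(t)h)$ and $\Psi=\Psi_\beta$, put
\[
\cM(t)=K\int\Psi(v)w\,dy,\qquad E(t)=\int\Gamma(|D\bar v|)w\,dy .
\]
At time $t_1$ we have $v\le1$, and so $K\Psi(v)\ge u/h$. Hence $\cM(t_1)\ge\cM_0:=\min\{1,8^{-m}|B_2|\}$.

\textbf{Step 3: The loss of mass.} Lemma \ref{lem:energy}, the product rule and \eqref{eq:Psi} give $\cM'\ge g$, where
\[
g=K\Theta(t,Kh)\Bigl(\frac Ec-c\int\bar v^{\,\theta}\zeta^{m-q}\,dy\Bigr)+\int\bigl(\bar v\,K\partial_tw-|K'|\,\bar v^{\,1+\beta}w\bigr)\,dy .
\]
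We estimate $g$ at times when $\cM\le1$. At such times $\int\bar vw\,dy\le1/K$. Since $m-q\ge\theta m$, H\"older's inequality gives
\[
\int\bar v^{\,\theta}\zeta^{m-q}\,dy\le\int_{B_4}(\bar vw)^\theta\,dy\le cK^{-\theta}.
\]
For almost every such time with $K\le K_0$ we have $K'=0$, and \eqref{eq:Theta} yields
\begin{equation}\label{eq:loss1}
g\ge-cK_0^{q-1}\Theta(t,h).
\end{equation}

Now let $K>K_0$, so that $K\Theta(t,Kh)=K^{-\sigma}|K'|$. The set $B'=\{\zeta(\cdot,t)>\eps K^{-\eps}/8\}$ is a ball of radius at least $n$. Outside $B'$, \eqref{eq:wt} shows that $K\partial_tw\ge|K'|w$, so the last integrand in $g$ is nonnegative there. It follows that
\begin{equation}\label{eq:g}
g\ge|K'|\Bigl(c^{-1}K^{-\sigma}E-cK^{-\sigma-\theta}-\int_{B'}\bar v^{\,1+\beta}\,dy\Bigr).
\end{equation}
On $B'$ we have $1\le cK^{m\eps}w$. Hence
\[
\int_{B'}\bar v\,dy\le Y:=cK^{m\eps-1},\qquad\int_{B'}\Gamma(|D\bar v|)\,dy\le cK^{m\eps}E .
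\]
If $K_0$ is large, then $Y\le Y_0$. Lemma \ref{lem:nash}, \eqref{eq:exponents} and \eqref{eq:eps} now give
\[
\int_{B'}\bar v^{\,1+\beta}\,dy\le cK^{-1-\eps}+cK^{-\sigma-\eps}E .
\]
For large $K_0$ the last term is absorbed by the first term in \eqref{eq:g}. Since $\sigma+\theta\ge1+\eps$, we arrive at
\begin{equation}\label{eq:loss2}
g\ge-cK^{-1-\eps}|K'| .
\end{equation}

\textbf{Step 4: Conclusion.} Let $s$ be the last time in $I$ at which $\cM\ge\cM_0$. Then $\cM\le1$ on $(s,t_2]$. Integrating \eqref{eq:loss1} and \eqref{eq:loss2} over this interval, we get
\[
\cM(t_2)\ge\cM_0-cK_0^{-\eps}-cK_0^{q-1}\ell_0 .
\]
We choose first $K_0$ large and then $\ell_0$ small, so that the right-hand side is at least $\cM_0/2$. On the other hand, by \eqref{eq:Psi},
\[
\cM(t_2)\le\frac ch\int_{B_{n+1}}\min\{u(x_0+ry,t_2),K(t_2)h\}\,dy .
\]
Together with \eqref{eq:Kstar}, this proves the lemma.
\end{proof}

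\subsection{From a point value to mass}
The next lemma concerns solutions. It uses their continuity, that is, Theorem \ref{thm:holder}. The proof of that theorem in Section \ref{sec:holder} does not depend on the present section.

\begin{lemma}\label{lem:point}
There is $\alpha=\alpha(\data)\in(0,1)$ with the following property. Let $u$ be a weak solution with $0\le u\le M$. Let $r\le1/5$ and $B_{5r}(x_0)\times[t_0,t_1]\Subset\Omega_T$. If $k_1>0$ satisfies
\[
\alpha k_1\ge\mu r,\qquad\int_{t_0}^{t_1}\Theta(t,k_1)\,dt\ge1,\qquad\sup_{B_r(x_0)}u(\cdot,t_1)\ge k_1,
\]
then $\fint_{B_{3r}(x_0)}u(x,t_1)\,dx\ge\alpha k_1$.
\end{lemma}

\begin{proof}
Note that $\mu r\le k_1\le M$. For an interval $J$, write $\|J\|=\int_J\Theta(t,k_1)\,dt$. The number $\eps\in(0,1/2)$ will be fixed at the end, and the constants $c$ do not depend on it.

\textbf{Step 1: Selection of a point.} For a point $\hat z=(\hat x,\hat t)\in B_{2r}(x_0)\times[t_0,t_1]$ with $U:=u(\hat z)\ge k_1$, put
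\[
\rho=\eps r\Bigl(\frac{k_1}U\Bigr)^{1/N},\qquad\hat\Theta(t)=\frac{H(\hat x,t,U/(2\rho))}{(U/2)^2}.
\]
Thus $\hat\Theta$ is the function \eqref{eq:clock} for the ball $B_\rho(\hat x)$ at the level $U/2$. Lemma \ref{lem:freeze}, applied with $k=k_1$ and $s=Ur/(2k_1\rho)\ge1$, gives
\[
\hat\Theta(t)\ge c^{-1}\eps^{-p}\Bigl(\frac U{k_1}\Bigr)^\chi\Theta(t,k_1).
\]
Suppose that $\|[t_0,\hat t]\|\ge c\,\eps^p(k_1/U)^\chi$. Then there is a closed interval $J(\hat z)\subset[t_0,\hat t]$ with right endpoint $\hat t$ such that
\[
\int_{J(\hat z)}\hat\Theta\,dt=1,\qquad\|J(\hat z)\|\le c\,\eps^p\Bigl(\frac{k_1}U\Bigr)^\chi .
\]
In this case we put $Q(\hat z)=B_{5\rho}(\hat x)\times J(\hat z)$.

Start from a point $z^0\in\overline{B_r(x_0)}\times\{t_1\}$ with $u(z^0)\ge k_1$. If $Q(z^j)$ contains a point at which $u>\frac54u(z^j)$, call it $z^{j+1}$. Otherwise stop. Since $u(z^j)\ge(5/4)^jk_1$ and $\chi>0$, the radii of the cylinders add up to at most $c\,\eps r$, and the bounds for $\|J(z^j)\|$ add up to at most $c\,\eps^p$. If $\eps$ is small, it follows by induction that all these cylinders are well defined and contained in
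\begin{equation}\label{eq:region}
B_{2r}(x_0)\times\bigl\{t\in[t_0,t_1]:\|[t,t_1]\|\le c\,\eps^p\bigr\}.
\end{equation}
Because $u$ is bounded, the process stops at some point $\hat z$. With $U$ and $\rho$ as above, we then have $u\le\frac54U$ in $Q(\hat z)$.

\textbf{Step 2: Mass near the selected point.} The function $\tilde u=\frac54U-u$ is a continuous solution of an equation with the same structure, and $0\le\tilde u\le2M$ in $Q(\hat z)$. We also have $U/2\ge\mu\rho$. Consider Lemma \ref{lem:degiorgi} for $\tilde u$ in $Q(\hat z)$, with the constant level $U/2$ and with $2M$ in place of $M$. Its conclusion fails, because $\tilde u(\hat z)=U/4$. Hence there is $s\in J(\hat z)$ with
\[
\bigl|\{x\in B_{2\rho}(\hat x):u(x,s)>U/4\}\bigr|>\eps_0|B_{2\rho}(\hat x)| .
\]
By the choice of $\rho$,
\[
\fint_{B_{2r}(x_0)}u(x,s)\,dx\ge\frac{\eps_0U}4\Bigl(\frac\rho r\Bigr)^N=\frac{\eps_0\eps^N}4k_1=:h .
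\]

\textbf{Step 3: Return to the time $t_1$.} By \eqref{eq:Theta} and \eqref{eq:region},
\[
\int_s^{t_1}\Theta(t,h)\,dt\le\Bigl(\frac{k_1}h\Bigr)^{2-p}\|[s,t_1]\|\le c\,\eps^{p-N(2-p)}=c\,\eps^{N\chi}.
\]
Fix $\eps$ so small that this is at most $\ell_0$, and put $\alpha=c_0\eps_0\eps^N/4$. Then $h\ge\alpha k_1\ge\mu r$, so $h$ is a level. If $s<t_1$, Lemma \ref{lem:spreading} with $n=2$ gives $\fint_{B_{3r}(x_0)}u(x,t_1)\,dx\ge c_0h=\alpha k_1$. If $s=t_1$, the same bound holds because $c_0<2^{-N}$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{thm:holder}}\label{sec:holder}
We use Proposition \ref{prop:expansion} with $2M$ in place of $M$. Put
\[
\Lambda=\Lambda_*(1/2),\qquad\eta=e^{-\Lambda\tau_*(1/2)}\le e^{-1},\qquad\delta=\eta^2/8 .
\]
Fix $(x_0,t_0)\in\Omega_T$. Choose $r_0\le\eta/2$ such that $B_{5r_0}(x_0)\Subset\Omega$ and $c_HM^2(2r_0/\eta)^p<t_0$. For $j\ge0$, let
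\[
r_j=\delta^jr_0,\qquad\omega_j=2M(1-\eta/4)^j,
\]
and let $k_j$ be the $\Lambda$-curve for $B_{r_j}(x_0)$ with $k_j(t_0)=\eta\omega_j/4$.

\textbf{Step 1: The cylinders.} The ratio $\omega_j/r_j$ increases with $j$, so $k_j(t)/r_j\ge\eta/(2r_0)\ge1$ for $t\le t_0$. As long as $k_j\le\omega_j/2$, conditions (H1) and (H2) give
\begin{equation}\label{eq:Hbounds}
c_H^{-1}\Bigl(\frac\eta{2r_0}\Bigr)^p\le H\Bigl(x_0,t,\frac{k_j}{r_j}\Bigr)\le c_H\Bigl(\frac{\omega_j}{r_j}\Bigr)^q .
\end{equation}
By \eqref{eq:identities} and the choice of $r_0$, there are times $0<t_j^-<t_j^+<t_0$ with
\[
k_j(t_j^-)=\omega_j/2,\qquad k_j(t_j^+)=\eta\,\omega_j/2 .
\]
On $[t_j^-,t_0]$ we have $r_j\le k_j\le M$, so $k_j$ is a level there. Put $Q_j=B_{5r_j}(x_0)\times[t_j^-,t_0]$. We claim that
\begin{equation}\label{eq:nested}
Q_{j+1}\subset B_{r_j}(x_0)\times[t_j^+,t_0].
\end{equation}
The inclusion in space holds because $\delta\le1/5$. Suppose that $t_{j+1}^-<t_j^+$. On $[t_j^+,t_0]$ we have $k_{j+1}\ge\eta\omega_j/8\ge k_j/4$, and hence $k_{j+1}/r_{j+1}\ge2\eta^{-2}k_j/r_j$. By (H1) and \eqref{eq:identities},
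\[
\frac{\omega_j^2}4\ge k_{j+1}(t_j^+)^2-k_{j+1}(t_0)^2\ge\frac2{\eta^2}\bigl(k_j(t_j^+)^2-k_j(t_0)^2\bigr)=\frac{3\omega_j^2}8 .
\]
This is a contradiction, and \eqref{eq:nested} follows.

\textbf{Step 2: Decay of the oscillation.} We show by induction that $\osc_{Q_j}u\le\omega_j$. This is clear for $j=0$. Assume it for some $j$, and let $l=\inf_{Q_j}u$. The functions $u-l$ and $l+\omega_j-u$ take values in $[0,2M]$ on $Q_j$, and their sum is $\omega_j$. At time $t_j^-$, one of them is at least $\omega_j/2=k_j(t_j^-)$ on at least half of $B_{4r_j}(x_0)$. Apply Proposition \ref{prop:expansion} to this function on $[t_j^-,t]$, for each $t\in[t_j^+,t_0]$. It shows that the function is at least $k_j(t)\ge\eta\omega_j/4$ in $B_{r_j}(x_0)\times[t_j^+,t_0]$. By \eqref{eq:nested}, $\osc_{Q_{j+1}}u\le\omega_{j+1}$.

\textbf{Step 3: Conclusion.} By \eqref{eq:identities}, \eqref{eq:Hbounds} and the bounds $r_j\le\omega_j\le2M$,
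\[
t_0-t_j^-\ge c^{-1}\omega_j^{2-q}r_j^q\ge c^{-1}r_j^{q+1}.
\]
Define $\gamma\in(0,1)$ by $\delta^{(q+1)\gamma}=1-\eta/4$. Then $\omega_j=2M(r_j/r_0)^{(q+1)\gamma}$, and Step 2 gives
\[
\osc_{B_\rho(x_0)\times(t_0-\rho,t_0)}u\le c\Bigl(\frac\rho{r_0^{q+1}}\Bigr)^\gamma\qquad\text{for }0<\rho\le c^{-1}r_0^{q+1}.
\]
The radius $r_0$ can be chosen uniformly for $(x_0,t_0)$ in a compact subset of $\Omega_T$. Hence $u$ has a continuous representative with the stated H\"older estimate.\qed

\subsection{Proof of Theorem \ref{thm:weak}}
Write $k_1=k(t_1)$ and $h=\alpha k_1$. We shall choose $\eta<\alpha$. Then $\mu r\le h\le M$, so $h$ is a level. Put $\ell(t)=\int_{t_1}^t\Theta(s,h)\,ds$. For $0<l\le k_1$ and $K\ge1$ we have $\min\{u/l,1\}\ge\min\{u,Kh\}/(Kk_1)$. Lemma \ref{lem:spreading} with $n=3$ therefore gives
\begin{equation}\label{eq:density}
\fint_{B_{4r}(x_0)}\min\Bigl\{\frac{u(x,t)}l,1\Bigr\}\,dx\ge\frac{c_0\alpha}{K_*(\ell(t))}\qquad\text{if }0<\ell(t)\le\ell_0\text{ and }0<l\le k_1 .
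\end{equation}

\textbf{Step 1: Constants.} Let
\[
\alpha_0=\min\Bigl\{4^{-N},\frac{c_0\alpha}{K_*(\ell_0)}\Bigr\},\qquad\Lambda_0=\Lambda_*(\alpha_0),
\]
and fix $\Lambda\ge\Lambda_0$. While $k_1/2\le k\le k_1$, \eqref{eq:Theta} shows that $\Theta(t,h)$ and $\Theta(t,k(t))$ are comparable, with a constant depending only on $p$, $q$ and $\alpha$. By \eqref{eq:identities}, there is $\ell_1=\ell_1(\data,\alpha,\Lambda)\in(0,\ell_0]$ such that
\begin{equation}\label{eq:ell1}
k(t)\le k_1/2\qquad\Longrightarrow\qquad\ell(t)\ge\ell_1 .
\end{equation}
Put
\[
\alpha_1=\frac{c_0\alpha}{K_*(\ell_1)},\qquad\Lambda_1=\max\{\Lambda,\Lambda_*(\alpha_1)\},\qquad\eta_1=e^{-\Lambda_1\tau_*(\alpha_1)},\qquad\eta=\frac{\alpha\eta_1}2e^{-\Lambda\tau_*(\alpha_0)} .
\]
Since $k(t_2)\le\eta k_1$, there is $t'\in(t_1,t_2)$ with $k(t')=\eta_1k_1/2$.

\textbf{Step 2: A good time.} We claim that some $t_*\in(t_1,t']$ satisfies
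\begin{equation}\label{eq:goodtime}
\fint_{B_{4r}(x_0)}\min\Bigl\{\frac{u(x,t_*)}{k(t_*)},1\Bigr\}\,dx\ge\alpha_0 .
\end{equation}
If $\ell(t')\ge\ell_0$, take $t_*$ with $\ell(t_*)=\ell_0$ and use \eqref{eq:density}.

Suppose instead that $\ell(t')<\ell_0$. Let $\tilde k$ be the $\Lambda_1$-curve with $\tilde k(t')=k(t')$. By \eqref{eq:comparison}, $\tilde k\ge k$ to the left of $t'$. Hence there is $s\in(t_1,t')$ with $\tilde k(s)=k_1/2$, and $k(s)\le k_1/2$. By \eqref{eq:ell1}, $\ell_1\le\ell(s)<\ell_0$. Thus the right-hand side of \eqref{eq:density} is at least $\alpha_1$ for $t=s$ and $l=\tilde k(s)$. Since $\tilde k(t')=\eta_1\tilde k(s)$, Proposition \ref{prop:expansion} applies to $\tilde k$ on $[s,t']$. It gives $u(\cdot,t')\ge k(t')$ in $B_r(x_0)$. As $\alpha_0\le4^{-N}$, \eqref{eq:goodtime} holds with $t_*=t'$.

\textbf{Step 3: Conclusion.} We have $k(t_2)\le\eta k_1\le e^{-\Lambda\tau_*(\alpha_0)}k(t_*)$. By \eqref{eq:goodtime}, Proposition \ref{prop:expansion} applies to $k$ on $[t_*,t_2]$. Hence $u(\cdot,t_2)\ge k(t_2)$ almost everywhere in $B_r(x_0)$.\qed

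\subsection{Proof of Theorem \ref{thm:harnack}}
Let $\alpha$ be the constant of Lemma \ref{lem:point}, and let $\Lambda_0$ and $\eta$ be given by Theorem \ref{thm:weak} for this $\alpha$. Suppose that $\sup_{B_r(x_0)}u(\cdot,t_1)\ge k(t_1)$. Then $k(t_1)\le M$. Since $\eta<\alpha$, we also have $\alpha k(t_1)\ge k(t_2)\ge\mu r$. Lemma \ref{lem:point} gives
\[
\fint_{B_{3r}(x_0)}u(x,t_1)\,dx\ge\alpha\,k(t_1).
\]
By Theorem \ref{thm:weak} and the continuity of $u$, we conclude that $u(\cdot,t_2)\ge k(t_2)$ in $B_r(x_0)$.

Inequality \eqref{eq:forward} is a special case of this implication. In the situation of \eqref{eq:backward} we have $u(x_0,t_2)<k(t_2)$. The implication then forces
\[
\sup_{B_r(x_0)}u(\cdot,t_1)<k(t_1)=2\eta^{-1}u(x_0,t_2),
\]
which is \eqref{eq:backward}.\qed

\end{document}
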